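\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\SO}{\mathrm{SO}}

\begin{document}

\title[Zero in the spectrum]
{The zero-in-the-spectrum question for five-manifolds and K\"ahler
threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lott asked whether zero always lies in the spectrum of the Hodge Laplacian
on the universal covering of a closed manifold. Farber and Weinberger found
counterexamples in all dimensions $n\geq 6$. We show that the answer is also
negative in dimension five, and we determine the fundamental groups that
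occur. In the opposite direction, we prove that zero lies in the spectrum of
every regular covering of a compact K\"ahler manifold of complex dimension at
most three. More precisely, the quotient of the covering by some amenable
normal subgroup of the deck group carries a non-zero $L^2$-harmonic form.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We say that zero lies in the spectrum of a complete Riemannian manifold if it
lies in the $L^2$-spectrum of the Hodge Laplacian on $p$-forms for some $p$.
Gromov conjectured that this holds for the universal covering of every closed
aspherical manifold, see \cite[Conjecture~11.1]{KKL}. Lott \cite{Lott}
studied the question without the assumption of asphericity. Combined with
geometrization, his results give a positive answer for universal coverings of
closed manifolds of dimension at most three. In dimension four he obtained a
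positive answer for several classes, among them the compact complex surfaces.

In high dimensions the answer is negative. The next theorem was proved by
Farber and Weinberger for the product $F_2\times F_2\times F_2$ of three free
groups, which satisfies its hypothesis, and by Higson, Roe and Schick in
general. Homology is always unreduced unless we say otherwise.

\begin{thm}[\cite{FW,HRS}] \label{thm_known}
Let $G$ be a finitely presented group with $H_k(G;\ell^2G)=0$ for $k=0,1,2$.
For every $n\geq 6$ there is a closed $n$-manifold with fundamental group $G$
whose universal covering does not have zero in the spectrum.
\end{thm}

The method was developed further by Ye \cite{Ye}. Two questions arise at the
lower end of the range of Theorem~\ref{thm_known}. The first is what happens
in dimension five. The second is whether the positive answer for surfaces
extends to K\"ahler threefolds, although these have a real dimension in which
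smooth counterexamples exist. We answer both questions.

\begin{thm} \label{thm_five}
For a finitely presented group $G$ the following are equivalent.
\begin{enumerate}
\item $H_k(G;\ell^2G)=0$ for $k=0,1,2$.
\item There is a closed connected smooth $5$-manifold with fundamental group
$G$ whose universal covering does not have zero in the spectrum.
\end{enumerate}
In particular, Lott's question has a negative answer in dimension five.
\end{thm}

For a closed connected manifold $M$ and a quotient $\Gamma$ of $\pi_1(M)$ we
write $M_\Gamma$ for the regular covering with deck group $\Gamma$.

\begin{thm} \label{thm_kahler}
Let $X$ be a compact connected K\"ahler manifold of complex dimension at most
three, and let $\Gamma$ be any quotient of $\pi_1(X)$. Then $\Gamma$ has an
amenable normal subgroup $N$ such that $X_{\Gamma/N}$ carries a non-zero
$L^2$-harmonic form. Consequently zero lies in the spectrum of $X_\Gamma$.
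\end{thm}

Nothing is assumed about $\Gamma$ or about the higher homotopy groups of $X$.
Thus Theorem~\ref{thm_kahler} includes Gromov's conjecture for aspherical
K\"ahler threefolds. The known sufficient conditions for that conjecture, such
as K\"ahler hyperbolicity \cite{Gromov} or the strong Novikov conjecture, are
surveyed in \cite[Section~11]{KKL}. Complex tori show that the subgroup $N$
cannot be omitted.

A large part of the proof works in every dimension and gives the following.

\begin{thm} \label{thm_fibred}
Let $X$ be a smooth complex projective variety and let $\Gamma$ be a quotient
of $\pi_1(X)$. Suppose that there is a surjective morphism with connected
fibres from $X$ to a variety of dimension at most two, and that the
fundamental group of a general fibre has amenable image in $\Gamma$. Then
$\Gamma$ has an amenable normal subgroup $N$ such that $X_{\Gamma/N}$ carries
a non-zero $L^2$ holomorphic form of degree at most two. Consequently zero
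lies in the spectrum of $X_\Gamma$.
\end{thm}

Section~\ref{sec_five} contains the proof of Theorem~\ref{thm_five}, which is
short. Its algebraic part is the argument of \cite{FW,HRS}. Farber and
Weinberger embed a $3$-complex in $\R^{n+1}$, and this is the source of the
bound $n\geq6$. We attach $3$-handles to a $6$-manifold instead. For this it
is enough to embed $2$-spheres in a $5$-manifold, as in Kervaire's
construction of homology spheres \cite{Kervaire}.

Theorems~\ref{thm_kahler} and~\ref{thm_fibred} are proved in
Section~\ref{sec_kahler}. The use of the $L^2$-index theorem to produce
holomorphic forms on coverings goes back to Atiyah and Gromov
\cite{Atiyah,Gromov}, see also \cite{Kollar}, and the use of orbifold bases
follows Campana \cite{Campana}. The idea of using a topological hypothesis to
keep the minimal model program of a threefold within smooth varieties appears
in work of Claudon and H\"oring \cite{CH} and of Hao and Schreieder \cite{HS}
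on other questions.

We do not settle Lott's question for general closed $4$-manifolds, or for
general K\"ahler manifolds of complex dimension at least four.

\section{Preliminaries}

\subsection{The spectrum of a covering}

Let $M$ be a closed connected Riemannian manifold with a smooth
triangulation, and let $\Gamma$ be a quotient of $\pi_1(M)$. The boundary
operators $\partial$ of the complex $C_*(M;\ell^2\Gamma)$ of square summable
chains on $M_\Gamma$ are matrices over $\Z\Gamma$. This complex is exact if
and only if the combinatorial Laplacian
$\partial\partial^*+\partial^*\partial$ is invertible. The same condition is
equivalent to exactness of the adjoint cochain complex.

We use the following comparison results of Dodziuk, Efremov, Gromov and
Shubin, see \cite[Theorems~1.59 and~2.68]{Luck} and \cite[Section~1]{FW}.

\begin{prop} \label{prop_compare}
\leavevmode
\begin{enumerate}
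\item Zero does not lie in the spectrum of $M_\Gamma$ if and only if
$H_*(M;\ell^2\Gamma)=0$.
\item The space of $L^2$-harmonic $p$-forms on $M_\Gamma$ is isomorphic to the
reduced $\ell^2$-homology of $M_\Gamma$ in degree $p$.
\end{enumerate}
\end{prop}

Hence neither the presence of zero in the spectrum nor the existence of
$L^2$-harmonic forms depends on the metric of $M$. The next lemma is also
well known.

\begin{lemma} \label{lem_amenable}
Let $N$ be an amenable normal subgroup of $\Gamma$. If zero lies in the
spectrum of $M_{\Gamma/N}$, then it lies in the spectrum of $M_\Gamma$.
\end{lemma}

\begin{proof}
As $N$ is amenable, the representation $\ell^2(\Gamma/N)$ is weakly contained
in $\ell^2\Gamma$. So the quotient map extends to a unital homomorphism
$C^*_r\Gamma\to C^*_r(\Gamma/N)$ of reduced group $C^*$-algebras. If the
combinatorial Laplacian of $M_\Gamma$ is an invertible operator, then it is
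invertible as a matrix over $C^*_r\Gamma$. Its image is the combinatorial
Laplacian of $M_{\Gamma/N}$, which is then invertible too.
\end{proof}

\subsection{Orbifold curves and surfaces} \label{sec_orbifolds}

Let $F$ be a compact connected Riemann surface and let
$D=\sum(1-1/m_i)x_i$ with distinct points $x_i$ and positive integers $m_i$.
The group $\pi_1(F,D)$ is the quotient of $\pi_1(F\setminus\{x_i\})$ by the
$m_i$-th powers of small loops around the $x_i$. The following is classical.

\begin{lemma} \label{lem_curves}
The group $\pi_1(F,D)$ is finite if $\deg(K_F+D)<0$ and virtually abelian if
$\deg(K_F+D)=0$.
\end{lemma}

Let $Q$ be a finitely generated group. By a \emph{projective $Q$-manifold} we
mean a connected complex manifold $S$ with a faithful, properly discontinuous,
holomorphic action of $Q$ such that $T=S/Q$ is a projective variety. The
action need not be free. Let $p\colon S\to T$ be the quotient map and set
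$D=\sum(1-1/m_i)D_i$, where $m_i$ is the order of ramification of $p$ over the
prime divisor $D_i$. Then
\[
K_S=p^*(K_T+D).
\]
The variety $T$ has quotient singularities, so it is $\Q$-factorial, and the
pair $(T,D)$ is klt \cite[Proposition~5.20]{KM}.

The manifold $S$ has a $Q$-invariant K\"ahler metric. To see this, embed $T$
in projective space and let $\omega_0\geq0$ be the pull-back of the
Fubini--Study form. Cover $T$ by finitely many open sets over which $S$ has
invariant strictly plurisubharmonic functions $u_a$. Choose a subordinate
partition of unity $\chi_a$ consisting of restrictions of smooth functions on
projective space, and put $u=\sum(\chi_a\circ p)u_a$. The Levi form of $u$ is
positive on the kernel of $dp$, which is the null space of $\omega_0$. By
compactness of $T$, the form $\omega_0+\varepsilon i\partial\bar\partial u$ is
positive for small $\varepsilon>0$.

Integration of invariant Chern forms over the quotient defines Chern numbers,
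which we denote by $c_1[S/Q]$, $c_1^2[S/Q]$ and so on. We need three known
results about them.

\begin{prop} \label{prop_tools}
Let $S$ be a projective $Q$-manifold.
\begin{enumerate}
\item \textup{(}$L^2$-index theorem, \cite{Atiyah} for free and \cite{Wang} for
proper actions.\textup{)} Let $h^{0,q}_{(2)}$ be the von Neumann dimension of
the space of $L^2$-harmonic $(0,q)$-forms on $S$. Then
$\sum_q(-1)^qh^{0,q}_{(2)}$ is the integral of the Todd form over $S/Q$.
\item \textup{(}Bogomolov--Miyaoka--Yau inequality,
\cite[Theorems~0.1 and~3.6]{Langer}.\textup{)} If $\dim S=2$ and a positive
multiple of $K_T+D$ is effective, then $3c_2[S/Q]\geq(K_T+D)^2$.
\item If $K_T+D$ is numerically trivial or $-(K_T+D)$ is ample, then $Q$ is
amenable.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Part (3)]
The first Chern class of the K\"ahler orbifold $S/Q$ is represented by a
non-negative $(1,1)$-form. By the orbifold version of Yau's theorem
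\cite{Faulk} there is an invariant K\"ahler metric on $S$ with non-negative
Ricci curvature. It is complete since $T$ is compact. By volume comparison
$Q$ has polynomial growth \cite{Milnor}, so it is amenable.
\end{proof}

Recall that on a complete K\"ahler manifold the $L^2$ holomorphic $q$-forms
are exactly the $L^2$-harmonic forms of type $(q,0)$. They are the complex
conjugates of the $L^2$-harmonic forms of type $(0,q)$.

\section{Counterexamples in dimension five} \label{sec_five}

\subsection{Overview of the proof}

Let $M$ be a closed connected manifold with fundamental group $G$. The
classifying map induces surjections $H_k(M;\ell^2G)\to H_k(G;\ell^2G)$ for
$k\leq2$. By Proposition~\ref{prop_compare}, (2) implies (1) in
Theorem~\ref{thm_five}.

For the rest of this section we assume (1). In Step~1 we find a $2$-complex
whose only homology over the real $C^*$-algebra of $G$ is a free module in
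degree two. In Step~2 we find a basis of this module consisting of spheres.
These two steps follow \cite{FW,HRS}. In Step~3 we attach handles along the
spheres and pass to the boundary.

Write $V=\ell^2G$, and let $A$ be the norm closure of $\R G$ in the algebra of
bounded operators on $V$. If a self-adjoint matrix over $A$ is invertible as
an operator, then its inverse is a norm limit of real polynomials in the
matrix. Hence the inverse has entries in $A$.

\subsection{Step 1: A free module}

Let $K$ be a finite connected $2$-complex with $\pi_1(K)=G$ and with $n_k$
cells of dimension $k$. Let $\partial_1,\partial_2$ be the boundary matrices
of its universal covering, and put
\[
P=\ker(\partial_2\colon A^{n_2}\to A^{n_1}).
\]

\begin{lemma} \label{lem_free}
The complex $K$ can be chosen so that $P$ is a finitely generated free
$A$-module. The orthogonal projection $e$ of $V^{n_2}$ onto $H_2(K;V)$ has
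entries in $A$, and $P=eA^{n_2}$.
\end{lemma}

\begin{proof}
We have $H_k(K;V)=H_k(G;V)=0$ for $k=0,1$. Therefore
$\Delta_0=\partial_1\partial_1^*$ and
$\Delta_1=\partial_1^*\partial_1+\partial_2\partial_2^*$ are invertible, with
inverses defined over $A$. Since
$\partial_1\Delta_1^{-1}=\Delta_0^{-1}\partial_1$, every $z$ with
$\partial_1z=0$ satisfies $z=\partial_2\partial_2^*\Delta_1^{-1}z$. It follows
that $e=1-\partial_2^*\Delta_1^{-1}\partial_2$, that $P=eA^{n_2}$, and that
\[
0\to P\to A^{n_2}\to A^{n_1}\to A^{n_0}\to0
\]
is exact. This sequence splits, so $P\oplus A^{n_1}\cong A^{n_0+n_2}$. Taking
the wedge of $K$ with $n_1$ copies of $S^2$ replaces $P$ by $P\oplus A^{n_1}$.
\end{proof}

We fix such a complex $K$ and an isomorphism $b\colon A^r\to P$.

\subsection{Step 2: A basis of spheres}

By the Hurewicz theorem, $\pi_2(K)$ is the kernel of $\partial_2$ on
$(\Z G)^{n_2}$. In particular it is a countable subset of $P$.

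\begin{lemma} \label{lem_basis}
The module $P$ has a basis $y_1,\dots,y_r$ contained in $\pi_2(K)$.
\end{lemma}

\begin{proof}
Enumerate $\pi_2(K)$ as $x_1,x_2,\dots$ and let $L_m$ be the matrix with
columns $x_1,\dots,x_m$. A classifying space for $G$ is obtained from $K$ by
attaching $3$-cells along the $x_i$, and then cells of higher dimension. The
assumption $H_2(G;V)=0$ therefore says that the Hilbert space $eV^{n_2}$ is
the union of the subspaces $L_m(V^m)$. By Baire's theorem and the open mapping
theorem, some $L=L_m$ maps $V^m$ onto $eV^{n_2}$.

Then $B=LL^*+1-e$ is invertible and $e=LL^*B^{-1}$. Hence $b=La$, where
$a=L^*B^{-1}b$ is a matrix over $A$. If $a'$ is a matrix over $\Q G$ close
enough to $a$, then $b^{-1}La'$ is close to the identity, so
$La'\colon A^r\to P$ is an isomorphism. After multiplication by a positive
integer, $a'$ has entries in $\Z G$. The columns of $La'$ then lie in
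$\pi_2(K)$.
\end{proof}

Let $Y$ be obtained from $K$ by attaching $3$-cells along $y_1,\dots,y_r$. Its
boundary operator $\partial_3$ is an isomorphism $A^r\to eA^{n_2}$, and hence
also an isomorphism $V^r\to eV^{n_2}$. We conclude that
\begin{equation} \label{eq_acyclic}
H_*(Y;V)=0.
\end{equation}

\subsection{Step 3: Attaching handles}

\begin{proof}[Proof of Theorem~\ref{thm_five}]
Let $W_0$ be a parallelizable compact $6$-manifold which is homotopy
equivalent to $K$ and is built from handles of index at most two. It is
obtained by replacing the cells of $K$ by handles, with framings chosen so
that a trivialization of the tangent bundle extends over each handle.

The dual handles have index at least four, so the inclusion
$\partial W_0\to W_0$ induces isomorphisms on $\pi_1$ and $\pi_2$. Thus the
classes $y_j$ are represented by maps $S^2\to\partial W_0$. As
$\dim\partial W_0=5$, by general position we may take these maps to be
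pairwise disjoint embeddings. Their normal bundles are stably trivial of rank
three. They are trivial because $\pi_1(\SO(3))\to\pi_1(\SO)$ is an
isomorphism.

We can therefore attach $3$-handles along these spheres. The result is a
compact oriented $6$-manifold $W$ which is homotopy equivalent to $Y$. Put
$M=\partial W$. The dual handles of $W$ have index at least three, so $M$ is
connected and $\pi_1(M)\to\pi_1(W)=G$ is an isomorphism.

By \eqref{eq_acyclic} we have $H_*(W;V)=0$, and so $H^*(W;V)=0$.
Poincar\'e--Lefschetz duality with local coefficients gives
\[
H_k(W,M;V)\cong H^{6-k}(W;V)=0
\]
for all $k$. The exact sequence of the pair now shows that $H_*(M;V)=0$. By
Proposition~\ref{prop_compare}, zero does not lie in the spectrum of the
universal covering of $M$.
\end{proof}

\section{K\"ahler threefolds} \label{sec_kahler}

\subsection{Overview of the proof}

Until the last step $X$ is a smooth complex projective variety of dimension
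$n$ and $\Gamma$ is a quotient of $\pi_1(X)$. We measure how far the covering
can be pushed down to a smaller variety once amenable normal subgroups are
disregarded.

\begin{defn}
A \emph{reduction} of $(X,\Gamma)$ of dimension $d$ consists of
\begin{itemize}
\item a dominant morphism $f\colon X^\circ\to T^\circ$ from a non-empty
Zariski open subset of $X$ to a smooth connected quasi-projective variety of
dimension $d$,
\item a quotient $Q$ of $\Gamma$ by an amenable normal subgroup,
\item a homomorphism $\rho\colon\pi_1(T^\circ)\to Q$ such that
$\rho\circ f_*$ is the composition
$\pi_1(X^\circ)\to\pi_1(X)\to\Gamma\to Q$.
\end{itemize}
It is \emph{minimal} if $(X,\Gamma)$ has no reduction of smaller dimension.
\end{defn}

The map $\pi_1(X^\circ)\to\pi_1(X)$ is surjective, so $\rho$ is surjective and
defines a connected covering $T^\circ_Q$. We may always replace $T^\circ$ by a
smaller Zariski open set and $X^\circ$ by its preimage.

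In Step~1 we establish the basic properties of reductions. In Step~2 we
complete $T^\circ_Q$, for $d\leq2$, to a projective $Q$-manifold and run an
equivariant minimal model program on it. In Step~3 we show that for a minimal
reduction of dimension one or two the result is of general type, so that the
index theorem produces a holomorphic form. In Step~4 we treat the threefolds
which have no reduction of dimension at most two.

\subsection{Step 1: Properties of reductions}

\begin{lemma} \label{lem_compose}
Let $(f,Q,\rho)$ be a reduction, and let $g\colon T^\circ\to B$ be a dominant
morphism to a quasi-projective variety. Suppose that a general fibre $F$ of
$g$ is connected and that $\pi_1(F)$ has amenable image in $Q$. Then
$(X,\Gamma)$ has a reduction of dimension $\dim B$.
\end{lemma}

\begin{proof}
After shrinking $B$ and $T^\circ$ we may assume that $B$ is smooth and that
$g$ is a topological fibre bundle \cite{Verdier}. Then
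\[
\pi_1(F)\to\pi_1(T^\circ)\to\pi_1(B)\to1
\]
is exact. So the image $N$ of $\pi_1(F)$ is normal in $Q$, and $\rho$ induces
a homomorphism $\pi_1(B)\to Q/N$. The kernel of $\Gamma\to Q/N$ is an
extension of amenable groups and hence amenable. Thus $g\circ f$ gives a
reduction.
\end{proof}

The identity of $X$, with $Q=\Gamma$, is a reduction. Hence a surjective
morphism $X\to B$ with connected fibres gives a reduction of dimension
$\dim B$ whenever the fundamental group of its general fibre has amenable
image in $\Gamma$.

\begin{lemma} \label{lem_finite}
Let $(f,Q,\rho)$ be a reduction and let $T$ be a smooth projective
compactification of $T^\circ$ whose boundary is a divisor with simple normal
crossings. If $\gamma$ is a small loop around a component $D_0$ of the
boundary, then $\rho(\gamma)$ has finite order.
\end{lemma}

\begin{proof}
Choose a smooth projective modification $X'\to X$, isomorphic over $X^\circ$,
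on which $f$ extends to a morphism $f'\colon X'\to T$. We have
$\pi_1(X')=\pi_1(X)$. As $f'$ is surjective, some component $E$ of the divisor
$f'^*D_0$ dominates $D_0$. Let $m\geq1$ be its multiplicity. A small loop in
$X^\circ$ around a general point of $E$ is contractible in $X'$, and $f$ maps
it to a conjugate of $\gamma^m$. Hence $\rho(\gamma)^m=1$.
\end{proof}

For a holomorphic form $\alpha$ of top degree, the square of the $L^2$-norm is
a constant multiple of $\int\alpha\wedge\bar\alpha$ and does not depend on a
metric.

\begin{lemma} \label{lem_pullback}
Let $(f,Q,\rho)$ be a reduction of dimension $d$. If $T^\circ_Q$ carries a
non-zero $L^2$ holomorphic $d$-form $\alpha$, then so does $X_Q$.
\end{lemma}

\begin{proof}
Let $\omega$ be a K\"ahler form on $X$, and let $f'\colon X'\to T$ be as in
the previous proof. Shrink $T^\circ$ so that $f'$ is a submersion over it.
Since $\omega$ is closed, the integral of the pull-back of $\omega^{n-d}$ over
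the fibres of $f'$ above $T^\circ$ is a constant $v$.

The preimage $X_Q^\circ$ of $X^\circ$ in $X_Q$ is the fibre product
$X^\circ\times_{T^\circ}T^\circ_Q$. So $f$ lifts to a submersion
$\tilde f\colon X^\circ_Q\to T^\circ_Q$ with the same fibres as $f$. The form
$\beta=\tilde f^*\alpha$ is non-zero and holomorphic. With a constant $c>0$
depending only on $n$ and $d$, Fubini's theorem gives
\[
\int_{X_Q^\circ}|\beta|^2\,\omega^n
=c\int_{X_Q^\circ}i^{d^2}\beta\wedge\bar\beta\wedge\omega^{n-d}
\leq cv\int_{T^\circ_Q}i^{d^2}\alpha\wedge\bar\alpha<\infty .
\]
Square integrable holomorphic functions extend across proper analytic subsets.
Hence $\beta$ extends to $X_Q$.
\end{proof}

\subsection{Step 2: An equivariant minimal model}

Fix a reduction of dimension $d\in\{1,2\}$. A \emph{model} of it is a
projective $Q$-manifold $S$ such that, possibly after shrinking, $T^\circ$ is
a Zariski open subset of $T=S/Q$ over which $p\colon S\to T$ is the covering
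$T^\circ_Q\to T^\circ$. We use the notation $(T,D)$ from
Section~\ref{sec_orbifolds}.

\begin{lemma} \label{lem_model}
The reduction has a model.
\end{lemma}

\begin{proof}
Let $T_0$ be a compactification as in Lemma~\ref{lem_finite}, and let $U$ be a
small coordinate polydisc in $T_0$ adapted to the boundary. The group
$\pi_1(U\cap T^\circ)$ is abelian and generated by loops around boundary
components, so its image in $Q$ is finite. Each component of the preimage of
$U\cap T^\circ$ in $T^\circ_Q$ is therefore a finite covering of
$U\cap T^\circ$. By the theorem of Grauert and Remmert it extends uniquely to
a normal finite branched covering of $U$. These extensions glue to a connected
normal complex space $S_0$. The group $Q$ acts on $S_0$ faithfully and
properly discontinuously, with quotient $T_0$.

If $d=1$, then $S_0$ is smooth and we are done. If $d=2$, let $S\to S_0$ be
the minimal resolution. By its uniqueness the action lifts to $S$. The normal
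surface $T=S/Q$ has quotient singularities and a proper bimeromorphic map to
$T_0$. The exceptional curves of this map are $\Q$-Cartier and have a negative
definite intersection matrix, so some linear combination of them is relatively
ample. Hence $T$ is projective.
\end{proof}

\begin{lemma} \label{lem_mmp}
If $d=2$, then there is a model with one of the following properties.
\begin{enumerate}
\item $K_T+D$ is numerically trivial, or $-(K_T+D)$ is ample.
\item There is a morphism with connected fibres from $T$ onto a curve whose
general fibre $F$ satisfies $(K_T+D)\cdot F\leq0$.
\item $K_T+D$ is nef and big.
\end{enumerate}
\end{lemma}

\begin{proof}
Take any model and run the minimal model program for the klt surface pair
$(T,D)$, see \cite[Theorem~3.47]{KM}. After finitely many contractions of
curves we reach either a Mori fibre space or a pair with nef log canonical
divisor. In the second case this divisor is semiample \cite{Fujita}. So the
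final pair satisfies (1), (2) or (3). It remains to show that each contraction
leads from a model to a model.

Let $T\to T'$ be such a contraction and let $C$ be the contracted irreducible
curve. Then
\[
(K_T+D)\cdot C<0,\qquad C^2<0 .
\]
The irreducible components $E_j$ of $p^{-1}(C)$ form a locally finite family
which is permuted transitively by $Q$. We have $p^*C=m\sum_jE_j$ for some
$m\geq1$. We first show that the $E_j$ are compact.

Let $E$ be one of them, let $H$ be its stabilizer and let $\hat E$ be its
normalization. Then $\hat E/H$ is the normalization of $C$. For an
$H$-equivariant line bundle on $\hat E$, let $\deg_H$ denote the integral over
$\hat E/H$ of the Chern form of an invariant metric. It is independent of the
metric, and it is non-negative for the bundle of an invariant effective
divisor. We have
\begin{equation} \label{eq_degrees}
\deg_HK_S=(K_T+D)\cdot C<0,\qquad
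\deg_H\cO_S\Big(\sum_jE_j\Big)=\frac{C^2}{m}<0 .
\end{equation}
The components other than $E$ cut out an invariant effective divisor on
$\hat E$, so also $\deg_H\cO_S(E)<0$. By adjunction, the pull-back of $K_S+E$
to $\hat E$ is $K_{\hat E}$ plus the conductor divisor, which is invariant and
effective. Hence $\deg_HK_{\hat E}<0$.

This number is the degree of the log canonical divisor of the orbifold curve
$\hat E/H$. The Galois group of the branched covering $\hat E\to\hat E/H$ is a
quotient of the orbifold fundamental group, so it is finite by
Lemma~\ref{lem_curves}. Therefore $E$ is compact.

Now $\deg_H$ is a positive multiple of the ordinary degree. Thus
$K_S\cdot E<0$ and $E^2<0$, which means that $E$ is a smooth rational curve
with $E^2=-1$. The second inequality in \eqref{eq_degrees} becomes
\[
-1+\sum_{E_j\neq E}E\cdot E_j<0,
\]
so the $E_j$ are pairwise disjoint. Blowing all of them down gives a smooth
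surface $S'$ with a faithful and properly discontinuous action of $Q$. The
quotient $S'/Q$ is the normal surface obtained from $T$ by contracting $C$,
that is, $T'$. Its branch divisor is the image of $D$. So $S'$ is a model.
\end{proof}

\subsection{Step 3: Holomorphic forms from a minimal reduction}

\begin{prop} \label{prop_forms}
Suppose that $(X,\Gamma)$ has a reduction of dimension at most two. Let
$(f,Q,\rho)$ be a minimal reduction and let $d$ be its dimension. Then $X_Q$
carries a non-zero $L^2$ holomorphic $d$-form.
\end{prop}

\begin{proof}
If $d=0$, then $Q$ is trivial and we take a constant function on $X$. Let
$d\geq1$. Then $Q$ is not amenable, since otherwise $\Gamma$ would be amenable
and the map to a point would give a reduction. By Lemma~\ref{lem_pullback} it
suffices to find a non-zero $L^2$ holomorphic $d$-form on a model $S$.

Suppose that $d=1$. The group $Q$ is a quotient of $\pi_1(T,D)$, so
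$\deg(K_T+D)>0$ by Lemma~\ref{lem_curves}. Proposition~\ref{prop_tools}~(1)
gives
\[
h^{0,0}_{(2)}-h^{0,1}_{(2)}=-\tfrac12\deg(K_T+D)<0 .
\]
Hence $h^{0,1}_{(2)}>0$, as required.

Suppose that $d=2$, and choose $S$ as in Lemma~\ref{lem_mmp}. Case (1) of that
lemma is excluded by Proposition~\ref{prop_tools}~(3).

In case (2), a general fibre $F$ is a smooth curve in the smooth locus of $T$.
It meets $T\setminus T^\circ$ transversally, in general points of the
one-dimensional components. A small loop in $F$ around such a point has order
$m_i$ in $Q$ if the point lies on $D_i$, and is trivial in $Q$ if the point
does not lie on $D$. So the image of $\pi_1(F\cap T^\circ)$ in $Q$ is a
quotient of $\pi_1(F,D|_F)$. We have
\[
\deg(K_F+D|_F)=(K_T+D)\cdot F\leq0,
\]
so this image is amenable by Lemma~\ref{lem_curves}. Lemma~\ref{lem_compose}
gives a reduction of dimension one, which contradicts minimality.

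Thus $K_T+D$ is nef and big, and $c_1^2[S/Q]=(K_T+D)^2>0$. From
Proposition~\ref{prop_tools}~(1) and~(2) we get
\[
h^{0,0}_{(2)}-h^{0,1}_{(2)}+h^{0,2}_{(2)}
=\frac{c_1^2[S/Q]+c_2[S/Q]}{12}\geq\frac{(K_T+D)^2}{9}>0 .
\]
As $Q$ is infinite, $S$ is complete and of infinite volume, so
$h^{0,0}_{(2)}=0$. Hence $h^{0,2}_{(2)}>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_fibred}]
By the remark after Lemma~\ref{lem_compose} there is a reduction of dimension
at most two. Apply Proposition~\ref{prop_forms} and Lemma~\ref{lem_amenable}.
\end{proof}

\subsection{Step 4: Threefolds}

We call $(X,\Gamma)$ \emph{strongly acyclic} if $X_{\Gamma/N}$ has no non-zero
$L^2$-harmonic form for any amenable normal subgroup $N$ of $\Gamma$. The next
two lemmas control the birational contractions of such a pair.

\begin{lemma} \label{lem_blowdown}
Let $X\to X'$ be a birational morphism of smooth projective varieties, and use
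it to identify their fundamental groups. If $(X,\Gamma)$ is strongly acyclic,
then so is $(X',\Gamma)$.
\end{lemma}

\begin{proof}
The morphism has degree one. By Poincar\'e duality, the induced map between
the cellular chain complexes of the universal coverings has an equivariant
right inverse up to chain homotopy. So for every quotient $Q$ of the
fundamental group, the reduced $\ell^2$-homology of $X_Q$ surjects onto that
of $X'_Q$. Now use Proposition~\ref{prop_compare}~(2).
\end{proof}

\begin{lemma} \label{lem_divisor}
Let $\dim X=3$, and suppose that $X$ contains a simply connected prime divisor
$E$ with $E^3\neq0$. Then $X_\Gamma$ carries a non-zero $L^2$-harmonic
$2$-form.
\end{lemma}

\begin{proof}
Let $U$ be an open neighbourhood of $E$ which deformation retracts onto $E$.
Choose a Hermitian metric on $\cO_X(E)$ for which the canonical section has
length one outside a compact subset of $U$. Its Chern form $\eta$ is closed,
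has compact support in $U$, and satisfies $\int\eta^3=E^3\neq0$. As $U$ is
simply connected, it lifts isomorphically to $X_\Gamma$. We regard $\eta$ as a
compactly supported form on one such lift.

If the harmonic part of $\eta$ were zero, then $\eta$ would be the $L^2$-limit
of forms $d\beta_i$ with $\beta_i$ smooth and compactly supported. Stokes'
theorem would then give
$\int\eta^3=\lim\int d\beta_i\wedge\eta^2=0$.
\end{proof}

\begin{prop} \label{prop_threefold}
If $X$ is a smooth projective variety of dimension at most three, then no pair
$(X,\Gamma)$ is strongly acyclic.
\end{prop}

\begin{proof}
Suppose that there is a strongly acyclic pair, and choose one for which the
Picard number of $X$ is smallest. By Proposition~\ref{prop_forms} it has no
reduction of dimension at most two. In particular $\dim X=3$, and the
following holds.
\begin{itemize}
\item[$(*)$] There is no morphism with connected fibres from $X$ onto a
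projective variety of dimension at most two whose general fibre has amenable
fundamental group.
\end{itemize}

Assume first that $K_X$ is not nef. By Mori's classification
\cite[Theorems~3.3 and~3.5]{Mori} there is an extremal contraction $X\to X'$
of one of the following types.
\begin{itemize}
\item We have $\dim X'\leq2$ and the general fibre is a Fano manifold. Fano
manifolds are simply connected, so this contradicts $(*)$.
\item The variety $X'$ is smooth and projective, and $X$ is its blow-up along
a smooth curve. By Lemma~\ref{lem_blowdown} this contradicts the minimality of
the Picard number.
\item A prime divisor $E$ is contracted to a point. Here $E$ is isomorphic to
$\PP^2$, to $\PP^1\times\PP^1$ or to a quadric cone, and $\cO_E(-E)$ is ample.
Then $E$ is simply connected and $E^3=(E|_E)^2>0$. By Lemma~\ref{lem_divisor}
the pair is not strongly acyclic.
\end{itemize}

Thus $K_X$ is nef. By the abundance theorem for threefolds, due to Miyaoka and
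Kawamata \cite{Kawamata}, $K_X$ is semiample. Let $X\to X'$ be the associated
morphism with connected fibres. If $\dim X'\leq2$, then a general fibre is
smooth with torsion canonical bundle. Its fundamental group is virtually
abelian by the decomposition theorem \cite{Beauville}, which contradicts
$(*)$.

Hence $K_X$ is nef and big. Miyaoka's inequality \cite{Miyaoka} for a smooth
projective threefold with nef canonical bundle states that
$3K_X\cdot c_2(X)\geq K_X^3$. So the Todd genus of $X$ is
\[
-\frac{K_X\cdot c_2(X)}{24}\leq-\frac{K_X^3}{72}<0 .
\]
By Proposition~\ref{prop_tools}~(1), applied to $S=X_\Gamma$, there is a
non-zero $L^2$-harmonic form on $X_\Gamma$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_kahler}]
Every compact K\"ahler manifold of complex dimension at most three has
arbitrarily small deformations which are projective. This is clear for curves,
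and it is due to Kodaira \cite[Theorem~16.1]{Kodaira} for surfaces and to Lin
\cite[Theorem~1.1]{Lin} for threefolds. Hence $X$ is diffeomorphic to a smooth
projective variety. By Proposition~\ref{prop_compare} the assertions depend
only on the smooth manifold and on the quotient $\Gamma$, so we may assume that
$X$ is projective. Proposition~\ref{prop_threefold} gives the subgroup $N$ and
the harmonic form. By Lemma~\ref{lem_amenable}, zero lies in the spectrum of
$X_\Gamma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Atiyah}
M.~F. Atiyah, \emph{Elliptic operators, discrete groups and von Neumann
algebras}, Ast\'erisque \textbf{32--33} (1976), 43--72.

\bibitem{Beauville}
A.~Beauville, \emph{Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de
Chern est nulle}, J. Differential Geom. \textbf{18} (1983), 755--782.

\bibitem{Campana}
F.~Campana, \emph{Orbifolds, special varieties and classification theory},
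Ann. Inst. Fourier \textbf{54} (2004), 499--630.

\bibitem{CH}
B.~Claudon and A.~H\"oring, \emph{Threefolds with quasi-projective universal
cover}, arXiv:1009.3739.

\bibitem{FW}
M.~Farber and S.~Weinberger, \emph{On the zero-in-the-spectrum conjecture},
Ann. of Math. (2) \textbf{154} (2001), 139--154.

\bibitem{Faulk}
M.~Faulk, \emph{On Yau's theorem for effective orbifolds}, Expo. Math.
\textbf{37} (2019), 382--409.

\bibitem{Fujita}
T.~Fujita, \emph{Fractionally logarithmic canonical rings of algebraic
surfaces}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{30} (1984),
685--696.

\bibitem{Gromov}
M.~Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory},
J. Differential Geom. \textbf{33} (1991), 263--292.

\bibitem{HS}
F.~Hao and S.~Schreieder, \emph{Holomorphic one-forms without zeros on
threefolds}, Geom. Topol. \textbf{25} (2021), 409--444.

\bibitem{HRS}
N.~Higson, J.~Roe and T.~Schick, \emph{Spaces with vanishing
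$\ell^2$-homology and their fundamental groups (after Farber and Weinberger)},
Geom. Dedicata \textbf{87} (2001), 335--343.

\bibitem{Kawamata}
Y.~Kawamata, \emph{Abundance theorem for minimal threefolds}, Invent. Math.
\textbf{108} (1992), 229--246.

\bibitem{Kervaire}
M.~Kervaire, \emph{Smooth homology spheres and their fundamental groups},
Trans. Amer. Math. Soc. \textbf{144} (1969), 67--72.

\bibitem{KKL}
D.~Kirstein, C.~Kremer and W.~L\"uck, \emph{Some problems and conjectures
about $L^2$-invariants}, arXiv:2311.17830.

\bibitem{Kodaira}
K.~Kodaira, \emph{On compact analytic surfaces II, III}, Ann. of Math. (2)
\textbf{77} (1963), 563--626, and \textbf{78} (1963), 1--40.

\bibitem{Kollar}
J.~Koll\'ar, \emph{Shafarevich maps and automorphic forms}, Princeton
University Press, 1995.

\bibitem{KM}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties},
Cambridge University Press, 1998.

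\bibitem{Langer}
A.~Langer, \emph{Logarithmic orbifold Euler numbers of surfaces with
applications}, Proc. London Math. Soc. (3) \textbf{86} (2003), 358--396.

\bibitem{Lin}
H.-Y. Lin, \emph{Algebraic approximations of compact K\"ahler threefolds},
arXiv:1710.01083.

\bibitem{Lott}
J.~Lott, \emph{The zero-in-the-spectrum question}, Enseign. Math. (2)
\textbf{42} (1996), 341--376.

\bibitem{Luck}
W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and
$K$-theory}, Springer, 2002.

\bibitem{Milnor}
J.~Milnor, \emph{A note on curvature and fundamental group}, J. Differential
Geom. \textbf{2} (1968), 1--7.

\bibitem{Miyaoka}
Y.~Miyaoka, \emph{The Chern classes and Kodaira dimension of a minimal
variety}, Algebraic geometry, Sendai, 1985, Adv. Stud. Pure Math. \textbf{10}
(1987), 449--476.

\bibitem{Mori}
S.~Mori, \emph{Threefolds whose canonical bundles are not numerically
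effective}, Ann. of Math. (2) \textbf{116} (1982), 133--176.

\bibitem{Verdier}
J.-L. Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de
Bertini--Sard}, Invent. Math. \textbf{36} (1976), 295--312.

\bibitem{Wang}
H.~Wang, \emph{$L^2$-index formula for proper cocompact group actions},
J. Noncommut. Geom. \textbf{8} (2014), 393--432.

\bibitem{Ye}
S.~Ye, \emph{Homology equivalences of manifolds and zero-in-the-spectrum
examples}, arXiv:1301.6233.

\end{thebibliography}

\end{document}
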